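# A dichotomy for nearly optimal polynomial time estimators in high-dimensional linear regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider linear regression with an arbitrary design matrix and a parameter in a given ball. We ask for which balls a polynomial time estimator can be nearly minimax, in prediction risk, on every design. Zhang [*Ann. Statist.* **41** (2013) 2149–2175] found such an estimator for the $\ell_1$ ball and left the $\ell_q$ balls with $0<q<1$ open. Assuming the bipartite planted clique conjecture, we show that one exists for $\ell_q$ if and only if $q=1$ or $q\ge2$. More generally, we classify all symmetric quasi-norm balls. Up to subpolynomial factors, the tractable ones are the sums of an $\ell_1$ ball and a quadratically convex set, and a projected nearest neighbor estimator handles all of them. For the other balls, every polynomial time estimator loses a power of the dimension, whatever the form of its output. We also treat estimation of the parameter itself over the $\ell_1$ ball. There the best guarantee available in polynomial time is the square root of the minimax risk.

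## 1. Introduction

Most guarantees for high-dimensional regression require the design matrix to be nearly isometric on sparse vectors. Zhang [21] proposed a different goal: accept the design as it is, and match the minimax risk of that particular design. For the $\ell_1$ ball, his projected nearest neighbor estimator does this within a logarithmic factor in polynomial time. For $\ell_q$ balls with $q<1$ the estimator remains nearly optimal, but it needs a nonconvex projection. He asked whether this step can be carried out efficiently [21, Remark 6].

One other family of constraints is known to allow the same goal. It consists of the quadratically convex sets, such as $\ell_q$ balls with $q\ge2$, on which linear estimators are nearly optimal [7, 10]. In this paper we show that, among constraints that treat all coordinates alike, these two families and their sums are the only tractable ones. In particular, $q=1$ is an isolated point: the goal is out of reach for $q$ slightly smaller and for $q$ slightly larger.

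### 1.1. Problem setup

We observe $\widetilde y=X\theta+g$, where $X$ is a known $n\times p$ matrix and $g$ is a standard Gaussian vector. Since $X$ is arbitrary, unit noise variance is no restriction. For $K\subseteq\mathbb R^n$, put
$$R_M(K)=\sup_{y\in K}\mathbb E\|M(y+g)-y\|^2,\qquad R^*(K)=\inf_M R_M(K).$$
An estimator receives $X$ and $\widetilde y$, may be randomized, and may output any vector. It is *$F(p)$-optimal* for a sequence of sets $\Theta=\Theta_p\subset\mathbb R^p$ if
$$R_M(X\Theta)\le F(p)\,R^*(X\Theta)\quad\text{for every design }X\text{ and all large }p.$$

We call a compact set $\Theta$ a *symmetric ball* if it has three properties:

- it is invariant under permutations of the coordinates;
- $\theta\in\Theta$ and $|\theta'_j|\le|\theta_j|$ for all $j$ imply $\theta'\in\Theta$;
- $\Theta+\Theta\subseteq\kappa\Theta$, for a constant $\kappa$ independent of $p$.

Its *profile* is
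$$a(m)=\max\{a:\ a1_{\{1,\dots,m\}}\in\Theta\},\qquad 1\le m\le p.$$
We normalize $a(1)=1$ and assume that $a$ is computable in time polynomial in $p$. The balls have *exponent* $f$ if $f$ is continuous on $[0,1]$ and, uniformly in $m$,
$$a(m)=p^{-f(\log_p m)+o(1)}.$$
Since $a(m)/\kappa\le a(2m)\le a(m)$, every sequence of symmetric balls has a subsequence with an exponent. For $\ell_q$ we have $f(x)=x/q$.

We call $f$ *tame* if there is an $x_0\in[0,1]$ such that
$$f(x)=x\ \text{ on }[0,x_0],\qquad f(y)-f(x)\le (y-x)/2\ \text{ for }x_0\le x\le y\le1.$$

Our lower bounds rest on the bipartite planted clique conjecture of Brennan and Bresler [2], in the following weak form. A *null* instance is a uniformly random $n\times N$ matrix of zeros and ones. In a *planted* instance, a uniformly random set $T$ of $t$ rows and a uniformly random set $S$ of $k$ columns are chosen, and the entries in $T\times S$ are set to one.

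**Conjecture (BPC).** *Let $n,N,t,k$ be polynomial time computable functions of an integer parameter, each growing as a fixed positive power of it up to subpolynomial factors. Suppose that $t\le n^{1/2-\varepsilon}$ and $k\le N^{1/2-\varepsilon}$ for some $\varepsilon>0$. Then no randomized polynomial time test distinguishes null from planted instances with both error probabilities tending to zero.*

### 1.2. Main contribution

Our first result answers Zhang's question and covers every $q$.

**Theorem 1.** *Assume BPC and let $0<q\le\infty$. A polynomial time $p^{o(1)}$-optimal estimator for $\ell_q$ exists if and only if $q=1$ or $q\ge2$. Moreover, if $0<q<1$ and $0<\alpha<4/(3+q)$, no polynomial time estimator satisfies*
$$R_M(X\ell_q)\le p^{o(1)}\bigl(1+R^*(X\ell_q)\bigr)^{\alpha}\quad\text{for all }X.$$

The first assertion is a special case of our main theorem.

**Theorem 2.** *Let $\Theta_p$ be symmetric balls with exponent $f$.*

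1. *If $f$ is tame, there is a polynomial time $p^{o(1)}$-optimal projected nearest neighbor estimator.*
2. *If $f$ is not tame and BPC holds, there is a $c>0$ such that no polynomial time estimator is $p^c$-optimal.*

So, under BPC, whenever some efficient estimator is nearly optimal on all designs, a projected nearest neighbor estimator is. For example, the sorted $\ell_1$ norm with weights $\sqrt{\log(2p/j)}$ has a tame exponent, and so does the sum of the $\lceil\sqrt p\,\rceil$ largest absolute coordinates. The ball $\ell_\infty\cap\sqrt p\,\ell_1$ does not.

The result of [21] concerns prediction only. Our last theorem shows that this restriction is necessary, and finds the exact price of removing it. Write
$$\overline R_M(X)=\sup_{\|\theta\|_1\le1}\mathbb E\|M(X\theta+g)-\theta\|^2,\qquad \overline R^*(X)=\inf_M\overline R_M(X).$$

**Theorem 3.** *There is a polynomial time estimator with $\overline R_M(X)=O\bigl(\sqrt{\overline R^*(X)\log p}\bigr)$ for every $X$. Under BPC, for no $\alpha>1/2$ does a polynomial time estimator satisfy $\overline R_M(X)\le p^{o(1)}\overline R^*(X)^\alpha$ for every $X$.*

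The upper bound in Theorem 3 uses a known construction [6, 11]. The new part is that its exponent cannot be improved.

### 1.3. Intuition

An exponent can fail to be tame in two ways, and each needs its own reduction.

The first way is nonconvexity, as for $q<1$. Take a sparse regression model in which each relevant column is correlated with the response. This correlation makes the model easy. We cancel it by corrupting a small fraction of the rows, and we generate the resulting data from a planted clique instance. We then append the identity matrix to the design. The corruptions become additional sparse coefficients, and the data again follow an exact linear model with Gaussian noise. The parameter has about $n^{3/4}$ nonzero entries, each with signal-to-noise ratio at most $n^{1/4}$. The minimax risk over the corresponding $\ell_q$ ball is then at most about $n^{(3+q)/4}$, while an efficient estimator cannot achieve risk $o(n)$.

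The second way occurs for $1<q<2$. Here we hide a sparse combination of columns that is unusually long. An estimator that knows its direction pays for one extra dimension. An estimator that cannot find it loses the whole signal. We also have to show that the rest of $X\Theta$ has much smaller risk. Very sparse parameters are cheap because they have little entropy, and dense parameters are cheap because their images are short. Leaving a polynomial gap between these two effects is possible exactly when a convex exponent is not tame.

For Theorem 3 we hide a sparse vector in the kernel of the most accurately observed rows.

### 1.4. Related work

Raskutti, Wainwright and Yu [17] obtained minimax rates over $\ell_q$ balls under conditions on the design. Donoho, Liu and MacGibbon [7] identified quadratic convexity as the condition under which linear estimators are nearly minimax in the sequence model. Juditsky and Nemirovski [10] extended this to arbitrary designs, which covers $q\ge2$ in Theorem 1. Neykov gave efficient estimators for certain type-2 bodies [15], and for symmetric norm balls in the sequence model [16]. Theorem 2 shows that the latter result does not extend to all designs. Our estimator combines the one in [21] with a semidefinite program of the kind used in [10].

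Earlier lower bounds for sparse regression concern hard sparsity. Those of [8, 22] apply to algorithms that must output a sparse vector, and [9] gives reductions from lattice problems. For unrestricted output, Buhai, Ding and Tiegel [5] and Kelner, Koehler, Meka and Rohatgi [12] obtained a quadratic gap from the conjectured hardness of sparse PCA with a negative spike. Their gap for hard sparsity is larger than the one in Remark 2, under a different assumption.

Planted clique reductions for statistical problems go back to Berthet and Rigollet [1]. We use the passage from Bernoulli to Gaussian entries developed in [3, 14]. Cancelling a correlation by outliers is the mechanism behind the lower bound for *robust* sparse regression in [2], and absorbing outliers into identity columns is a standard device [18]. We combine the two to obtain an uncorrupted model. Regressing one column of a spiked matrix on the others is an idea of Bresler, Park and Persu [4]. Hiding sparse vectors in a design is related to the hardness of certifying restricted isometry [20].

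## 2. Preliminaries

### 2.1. Basic notation and definitions

We write $\|\cdot\|$ for the Euclidean norm and the operator norm, $x_j$ for the columns of $X$, and $\theta_1^*\ge\theta_2^*\ge\cdots$ for the sorted absolute values of $\theta$. Constants $C$ depend only on fixed quantities such as $\kappa$, $q$ and $f$. We write $A\lesssim B$ for $A\le(\log p)^CB$, where $p\ge3$. A quantity is *negligible* if it is smaller than every inverse polynomial.

As is customary for such reductions, algorithms may sample Gaussian variables and compute with real numbers; see [14] for discretization. All our estimates have polynomial slack, so the exponents used by the reductions may be taken rational.

For a symmetric ball,
$$\theta\in\Theta\ \Longrightarrow\ \theta^*_m\le a(m)\ \text{ for all }m\ \Longrightarrow\ \theta\in(\log p)^C\,\Theta. \tag{1}$$
For the second implication, split $\theta$ according to the ranks $[2^i,2^{i+1})$. Each of the $O(\log p)$ pieces lies in $\Theta$, and we add them in pairs.

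### 2.2. Minimax risk

We need one upper bound and one lower bound.

**Lemma 4.**

1. *If every point of $K$ is within distance $\delta$ of one of $J$ subspaces of dimension at most $d\ge1$, then $R^*(K)\le C(\delta^2+d+\log J)$.*
2. *Let $\Theta'\subset\mathbb R^p$ and $m\ge1$. If $\max_j\|x_j\|\cdot\sum_{j>m}\theta_j^*\le r$ for all $\theta\in\Theta'$, then $R^*(X\Theta')\le C(m+r)\log p$.*

*Proof.* (1) Let $\widehat y$ and $y_0$ be the points of the union of the subspaces nearest to $\widetilde y$ and to $y$. Then
$$\|\widehat y-y\|^2\le\delta^2+2\langle g,\widehat y-y_0\rangle\le\delta^2+2Z(\|\widehat y-y\|+\delta).$$
Here $Z$ is the largest norm of the projection of $g$ on $J$ fixed subspaces of dimension at most $d+1$, so $\mathbb EZ^2\le C(d+\log J)$.

(2) We use Maurey's sampling argument. The contribution to $X\theta$ of the coordinates outside the top $m$ is the expectation of a random multiple of a column, of norm at most $r$. An average of $\lceil r\rceil$ independent copies approximates it with expected squared error at most $r$. Now apply (1) to the spans of $m+\lceil r\rceil$ columns. ∎

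For a positive semidefinite matrix $A$ with eigenvalues $\lambda_i$, put $\Psi(A)=\sum_i\min(1,\lambda_i)$.

**Lemma 5.** *Let $\Theta$ be a symmetric ball, $\Gamma\ge1$, $\Sigma\succeq0$ and $\tau_j=\Sigma_{jj}^{1/2}$. If $\tau_m^*\le\Gamma a(m)$ for all $m$, then $\Psi(X\Sigma X^T)\lesssim\Gamma^2R^*(X\Theta)$.*

*Proof.* Draw $\theta\sim N(0,\Sigma/u^2)$, with $u=\Gamma(\log p)^C$. With probability at least $0.97$ we have $|\theta_j|\le3\tau_j\sqrt{1+\log p}/u$ for all $j$. By (1), this gives $\theta\in\Theta$ when $C$ is large.

The posterior of $X\theta$ is Gaussian, and its covariance has trace $\psi\ge\Psi(X\Sigma X^T)/(2u^2)$. By the inequalities of Anderson and of Paley and Zygmund, every estimator has squared error at least $\psi/2$ with probability at least $1/12$. Hence $R^*(X\Theta)\ge(1/12-0.03)\psi/2$. ∎

### 2.3. Random matrices and planted instances

**Lemma 6.** *Let $G$ be an $n\times N$ standard Gaussian matrix, with $n\le N\le n^C$. With probability $1-o(1)$, every set of $j$ columns forms a matrix of norm at most $C(\sqrt n+\sqrt{j\log N})$, and for all $v$,*
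$$\|Gv\|\le C\bigl(\sqrt n\|v\|+\sqrt{\log N}\,\|v\|_1\bigr),\qquad \|v\|\le C\Bigl(\frac{\|Gv\|_1}{n}+\sqrt{\frac{\log N}{n}}\,\|v\|_1\Bigr).$$

*Proof.* The first claim is the usual norm bound together with a union bound. The second follows by splitting $v$, in order of magnitude, into blocks of $\lceil n/\log N\rceil$ coordinates.

For the third, let $V=\{v:\|v\|=1,\ \|v\|_1\le c\sqrt{n/\log N}\}$. Symmetrization and contraction [13] give
$$\mathbb E\sup_{v\in V}\bigl|\|Gv\|_1-n\sqrt{2/\pi}\bigr|\le Ccn.$$
The supremum is a $\sqrt n$-Lipschitz function of $G$. So for small $c$, with probability $1-o(1)$, we have $\|Gv\|_1\ge n/2$ on $V$. Unit vectors outside $V$ satisfy the claim because of its last term. ∎

**Lemma 7.** *Put $\mu=1/\log n$. Let $U$ be an $n\times n$ random matrix that we sample independently of a BPC instance, and suppose $\|U\|\le1$ except with negligible probability. In polynomial time we can produce a matrix whose law, up to a negligible total variation distance, is that of*
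$$A=\Xi\quad\text{(null)},\qquad A=\mu(U1_T)1_S^T+\Xi\quad\text{(planted)}.$$
*Here $\Xi$ is standard Gaussian and independent of $T$, $S$ and the variables used to generate $U$.*

*Proof.* Let $\varphi$ be the standard normal density. Replace each one by a sample from $N(\mu,1)$. Replace each zero by a sample from the density proportional to $(2\varphi(z)-\varphi(z-\mu))_+$, obtained by rejection from $\varphi$. The discarded negative part has mass $e^{-\Omega(\log^2n)}$, so a fair bit becomes $N(0,1)$ up to a negligible error.

Call the resulting matrix $Z$. Output $UZ+(I-UU^T)^{1/2}G'$, where $G'$ is a fresh standard Gaussian matrix. ∎

**Lemma 8.** *In Lemma 7 put $\xi=\mu U1_T$, and suppose $\|\xi\|\ge n^c$ with probability $1-o(1)$, for some $c>0$. Consider a polynomial time algorithm that receives two indices $i\ne j$ and all columns of $A$ except $A_j$, and returns a vector $\widehat\xi$. Suppose that, when the instance is planted and $i,j$ are the two smallest elements of $S$, we have $\|\widehat\xi-\xi\|=o(\|\xi\|)$ with probability $1-o(1)$. Then BPC is false.*

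*Proof.* Run the algorithm on all pairs. Declare the instance planted if $\langle\widehat\xi,A_j\rangle>\|\widehat\xi\|\log n$ for some pair. For a null instance $A_j$ is independent of $\widehat\xi$, so this event has negligible probability. For the specified pair in a planted instance, $\langle\widehat\xi,A_j\rangle/\|\widehat\xi\|$ is $(1-o(1))\|\xi\|$ plus a standard normal variable. ∎

## 3. Projected nearest neighbor estimator for tame balls

For a symmetric ball, define
$$b(m)=\min_{m\le j\le p}\sqrt{j/m}\;a(j),\qquad \Gamma=\max_m\ \max\Bigl\{\frac{a(m)}{1/m+b(m)},\ \frac1{m\,a(m)}\Bigr\}\ge1.$$
Then $b\le a$, the sequence $b(m)$ is nonincreasing, and $mb(m)^2$ is nondecreasing. Define also
$$Q=\Bigl\{\theta:\sum_{j\le m}(\theta_j^*)^2\le mb(m)^2\text{ for all }m\Bigr\},\qquad \mathcal S=\bigl\{\Sigma\succeq0:(\Sigma_{jj}^{1/2})_{j\le p}\in Q\bigr\}.$$
The set $Q$ is quadratically convex. The set $\mathcal S$ is convex and compact, and it has a semidefinite representation of polynomial size.

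Put $H=1+\log p$. If $\theta\in\Theta$, then $\theta_m^*\le\Gamma/m+\Gamma b(m)$. Also $\sum_{j\le m}b(j)^2\le H\,mb(m)^2$. Therefore
$$\Theta\subseteq\Gamma H\,\ell_1+\Gamma\sqrt H\,Q. \tag{2}$$
Conversely, (1) shows that $\ell_1$ and $Q$ both lie in $\Gamma(\log p)^C\Theta$. So $\Gamma$ measures how far $\Theta$ is from $\ell_1+Q$.

**Algorithm 1.** *Input:* $X$ and $\widetilde y$.

1. Find $0\preceq W\preceq I$ that minimizes, within a factor 2,
$$\operatorname{tr}(I-W)+\max_{\Sigma\in\mathcal S}\operatorname{tr}(WX\Sigma X^T).$$
Let $P_1$ be the span of the eigenvectors of $W$ with eigenvalue below $1/2$.
2. Select columns greedily, each time taking one farthest from the span of those already selected. Let $d_1\ge d_2\ge\cdots$ be these distances, continued by zeros. Let $k$ be the largest index with $d_k\ge k$, or $0$ if there is none. Let $P_2$ be the span of the first $k$ selected columns.
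3. Let $P$ be the orthogonal projection on $P_1+P_2$. Output $P\widetilde y+\widehat y'$, where $\widehat y'$ is the point of $\Gamma H\,P^\perp X\ell_1$ nearest to $P^\perp\widetilde y$.

**Proposition 9.** *Algorithm 1 runs in polynomial time, and $R_M(X\Theta)\lesssim\Gamma^4R^*(X\Theta)$ for every symmetric ball and every design.*

The proof is in Section 6.1.

*Proof of Theorem 2(1).* Suppose $f$ is tame. Then $f(x)\le x$, so $ma(m)\ge p^{-o(1)}$ for all $m$. For $m\le p^{x_0}$ we have $a(m)\le p^{o(1)}/m$. For $m\ge p^{x_0}$ we have $a(m)\le p^{o(1)}b(m)$. Hence $\Gamma=p^{o(1)}$, and Proposition 9 applies. ∎

## 4. Computational lower bounds

We first locate the failure of tameness in a small range of scales. Put $\phi(x)=x-2f(x)$, so that $ma(m)^2=p^{\phi(\log_pm)+o(1)}$.

**Lemma 10.** *If $f$ is not tame, one of the following holds.*

*(A) There are $0<x<x+h\le1$ and $0<\gamma\le1$ such that $f(y)-f(x)\ge(1+\gamma)(y-x)$ for all $y\in[x,x+h]$.*

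*(B) The function $f$ is 1-Lipschitz, and there are $x$ and $0<\delta<h<\min(x,1-x)$ such that*
$$\phi(x+h)<\phi(x)-\delta,\qquad\max_{[x-\delta,\,x+h]}\phi<\phi(x)+\delta.$$

*Proof.* The function $f$ is nondecreasing and $f(0)=0$. If it is not 1-Lipschitz, there are $0<u<v$ and $0<\gamma\le1$ with $f(v)-f(u)>(1+\gamma)(v-u)$. Let $x$ minimize $f(y)-(1+\gamma)y$ on $[u,v]$. Then $x<v$, and (A) holds with $h=v-x$.

Otherwise $\phi$ is 1-Lipschitz. If $\phi'(x)=-\gamma\in(-1,0)$ at some interior point, then (B) holds with $h$ small and $\delta=\gamma h/2$.

In the remaining case, $\phi'\in\{-1\}\cup[0,1]$ wherever it exists. Tameness says that $\phi'=-1$ almost everywhere on an initial interval and $\phi'\ge0$ almost everywhere after it. Since $f$ is not tame, there are interior points $u<v$ with $\phi'(u)\ge0$ and $\phi'(v)=-1$. The maximum of $\phi(y)+y/2$ on $[u,v]$ is then attained at a point $x\in(u,v)$. So (B) holds with $h$ small and $\delta=h/4$. ∎

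Case (A) relies on the following construction, proved in Section 6.2. Fix $0<\varepsilon<1/20$ and put
$$t=\lceil n^{1/2-\varepsilon}\rceil,\quad k=\lceil n^{3/4}\rceil,\quad N=\lceil n^{3/2+\varepsilon}\rceil,\quad s=\lceil4n^{3/4+2\varepsilon}\rceil,\quad L=n^{1/4}.$$

**Proposition 11.** *A BPC instance with these parameters can be mapped in polynomial time to an $n\times(N+n)$ matrix $D$ and vectors $\widetilde y,w\in\mathbb R^n$. Up to a negligible total variation distance, the following hold.*

1. *In the null case, given $(D,\widetilde y)$, the vector $w$ is Gaussian with covariance $(4/5-o(1))I$.*
2. *In the planted case, $\widetilde y=Dv+g$, where $g$ is standard Gaussian and independent of $(D,v)$. The columns of $D$ have norm at most $L$. The vector $v$ has at most $s$ nonzero entries, and $\|v\|_\infty\le1$. Finally, $\|w-Dv\|^2=(1/5+o(1))n$ with probability $1-o(1)$.*

Suppose that a polynomial time algorithm computes from $(D,\widetilde y)$ a vector $\widehat y$ such that, in the planted case,
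$$\mathbb E\|\widehat y-Dv\|^2=o(n). \tag{3}$$
Then the event $\|\widehat y-w\|^2\le n/2$ has probability $1-o(1)$ in the planted case. By Anderson's inequality, it has probability $o(1)$ in the null case. So (3) contradicts BPC.

**Proposition 12.** *Assume BPC. In each of the cases (A) and (B), there is a $c>0$ such that no polynomial time estimator is $p^c$-optimal.*

The two cases are proved in Sections 6.3 and 6.4. Lemma 10 and Proposition 12 give Theorem 2(2).

*Proof of Theorem 1.* The exponent $x/q$ is tame exactly when $q=1$ or $q\ge2$. This gives the first assertion.

Now let $q<1$. Take $X=s^{1/q}D$ and $\theta=s^{-1/q}v\in\ell_q$, so that $p=N+n$. Put $m=\lceil sL^q\rceil$. Every vector in $\ell_q$ has $\sum_{j>m}\theta_j^*\le Cm^{1-1/q}$, and the columns of $X$ have norm at most $s^{1/q}L\le m^{1/q}$. Lemma 4(2) gives
$$R^*(X\ell_q)\le Cm\log p=n^{(3+q)/4+2\varepsilon+o(1)}.$$
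If $\alpha<4/(3+q)$ and $\varepsilon$ is small, the stated guarantee implies (3). ∎

**Remark 1.** We do not know the best value of $\alpha$ for $q<1$. The bounds of [21] show that its $\ell_1$ estimator has risk $\lesssim(1+R^*(X\ell_q))^{1/q}$ on $X\ell_q$. So the best exponent lies between $4/(3+q)$ and $1/q$.

**Remark 2.** For $s$-sparse parameters the minimax risk is $O(s\log p)$ on every design. Proposition 11 shows that, under BPC, no polynomial time estimator achieves risk $s^{4/3-\varepsilon}p^{o(1)}$ on every design.

**Remark 3.** Our reductions use instances in which $N$ is polynomially larger than $n$. We do not know whether the square case of BPC is enough.

## 5. Estimating the parameter

*Proof of Theorem 3.* We begin with the upper bound. By convex duality,
$$\omega_j:=\max\{h_j:\|h\|_1\le1,\ \|Xh\|\le1\}=\min_{u}\bigl(\|u\|+\|e_j-X^Tu\|_\infty\bigr).$$
Let $u_j$ be a minimizer, and put $\omega=\max_j\omega_j$. Testing $0$ against a maximizing $h$ shows that $\omega^2\le C\overline R^*(X)$.

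The vector $z$ with coordinates $\langle u_j,\widetilde y\rangle$ satisfies $\mathbb E\|z-\theta\|_\infty\le C\omega\sqrt{\log p}$. Let $\widehat\theta$ be a point of $\ell_1$ nearest to $z$ in the maximum norm. Then
$$\|\widehat\theta-\theta\|^2\le\|\widehat\theta-\theta\|_1\|\widehat\theta-\theta\|_\infty\le4\|z-\theta\|_\infty,$$
which proves the upper bound.

For the lower bound, choose $0<\varepsilon<\min(\alpha-1/2,\,1/2)$. Take $t=\lceil n^{1/2-\varepsilon}\rceil$, $k=n^2$ and $N=n^5$, and apply Lemma 7 with $U=I$. Given $i\ne j$, let $A'$ be $A$ with these two columns deleted. Write the parameter as $(v,z)\in\mathbb R^{N-2}\times\mathbb R^n$, and define a design with $2n$ rows by
$$X(v,z)=\bigl(n(A'v-\sqrt n\,z),\ 2\sqrt n\,z\bigr).$$
We give the estimator the response $(g',A_i)$, where $g'$ is fresh standard Gaussian noise.

Consider a planted instance with $i,j\in S$, and put $S'=S\setminus\{i,j\}$. Let $\theta=(v,z)$, with $v=1_{S'}/(2|S'|)$ and $z=A'v/\sqrt n$. Then
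$$X\theta=(0,\ \mu1_T+\zeta),\qquad\zeta\sim N(0,I/|S'|).$$
With probability $1-o(1)$ we have $\|\zeta\|=O(n^{-1/2})$. In that case $\|z\|_1=o(1)$, so $\theta\in\ell_1$. Moreover, given $(A',T,S)$, the response is within total variation distance $o(1)$ of $N(X\theta,I)$.

We claim that, with probability $1-o(1)$,
$$\overline R^*(X)\le C(\log n)/n. \tag{4}$$
The estimator proving (4) may depend on $T$. Put
$$\rho(y_1,y_2)=\|y_1\|/\sqrt n+|\langle y_2,1_T\rangle|/\sqrt t,$$
and minimize $\rho(\widetilde y-X\theta')$ over $\theta'\in\ell_1$. For any true parameter in $\ell_1$, denote the error of this estimator by $(v,z)$. It has $\ell_1$ norm at most 2, and $\rho(X(v,z))\le\lambda:=2\rho(g)$, where $\mathbb E\lambda^2\le C$. Thus $r=A'v-\sqrt nz$ satisfies $\|r\|\le\lambda/\sqrt n$, and the component of $\sqrt nz$ along $1_T$ has norm at most $\lambda/2$.

Let $G$ be the noise part of $A'$, so that $A'v-Gv$ is a multiple of $1_T$. On the rows outside $T$,
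$$\|G_{T^c}v\|_1\le\sqrt n\|z\|_1+\|r\|_1\le2\sqrt n+\lambda.$$
Lemma 6, applied to $G_{T^c}$ and then to $G$, gives
$$\|v\|\le C(1+\lambda)\sqrt{(\log n)/n},\qquad\|Gv\|\le C(1+\lambda)\sqrt{\log n}.$$
The component of $\sqrt nz$ orthogonal to $1_T$ has norm at most $\|Gv\|+\|r\|$. Hence $\|z\|\le C(1+\lambda)\sqrt{(\log n)/n}$, and (4) follows.

An estimator with the stated guarantee therefore has risk $n^{-\alpha+o(1)}=o(\mu^2t/n)$. Its output $(\widehat v,\widehat z)$ satisfies $\|2\sqrt n\,\widehat z-\mu1_T\|=o(\mu\sqrt t)$ with probability $1-o(1)$. By Lemma 8, this contradicts BPC. ∎

## 6. Proofs

### 6.1. Proof of Proposition 9

The three steps are a semidefinite program, a pivoted orthogonalization and a convex quadratic program. So they take polynomial time. Let $R=\Gamma^2(\log p)^CR^*(X\Theta)$ be the bound in Lemma 5.

*Step 1.* For $A\succeq0$,
$$\min_{0\preceq W\preceq I}\bigl[\operatorname{tr}(I-W)+\operatorname{tr}(WA)\bigr]=\Psi(A).$$
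By the minimax theorem, the optimal value in step 1 is $\max_{\Sigma\in\mathcal S}\Psi(X\Sigma X^T)$. Every $\Sigma\in\mathcal S$ has $\tau_m^*\le b(m)\le a(m)$, so this value is at most $R$.

We have $\dim P_1\le2\operatorname{tr}(I-W)$ and $P_1^\perp\preceq2W$. Also $\theta\theta^T\in\mathcal S$ for $\theta\in Q$. Therefore
$$\dim P_1\le4R,\qquad\|P^\perp X\theta\|^2\le4R\quad\text{for all }\theta\in Q. \tag{5}$$

*Step 2.* Suppose $k\ge1$. The matrix of the first $k$ selected columns factors as $O\operatorname{diag}(d_1,\dots,d_k)V$. Here $O$ has orthonormal columns and $V$ is upper triangular with unit diagonal. By the greedy rule, all entries of $V$ have absolute value at most 1. So $\det V=1$ and $\|V\|\le k$.

If $u$ singular values of $V$ exceed $1/2$, then $1\le k^u2^{-(k-u)}$. Hence $u\ge k/\log_2(2k)$. The matrix of selected columns thus has at least $k/\log_2(2k)$ singular values that are at least $d_k/2\ge k/2$.

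Apply Lemma 5 with $\Sigma$ equal to $k^{-2}$ times the identity on the selected coordinates. This is allowed because $1/k\le1/m\le\Gamma a(m)$ for $m\le k$. We obtain $k\lesssim R$, and so $d_{k+1}<k+1\lesssim R$.

If $k=0$, then $d_1<1$. The same lemma, applied to a single column, gives $d_1^2\le R$. In both cases $\max_j\|P^\perp x_j\|\le d_{k+1}$.

*Step 3.* The term $P\widetilde y$ contributes $\dim P\lesssim R$ to the risk. Put $y'=P^\perp X\theta$. By (2) and (5), there is a point $y_0\in\Gamma HP^\perp X\ell_1$ with $\|y'-y_0\|^2\le4\Gamma^2HR$. The choice of $\widehat y'$ gives
$$\|\widehat y'-y'\|^2\le\|y_0-y'\|^2+2\langle g,\widehat y'-y_0\rangle.$$
The last term has expectation at most $2\Gamma Hd_{k+1}\sqrt{2\log(2p)}$. This is $\lesssim\Gamma R$ when $k\ge1$. When $k=0$, we use instead
$$\|\widehat y'-y'\|\le\|y_0-y'\|+2\Gamma Hd_1.$$
In both cases the total risk is $\lesssim\Gamma^2R$. ∎

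### 6.2. Proof of Proposition 11

Put
$$d=n^{1/4+3\varepsilon},\qquad\rho=\frac{dt}{n},\qquad\beta=\sqrt{\log n},\qquad\sigma^2=\frac1{1+\beta^2},\qquad\Lambda=\frac{\mu\rho\sqrt k}{\beta}.$$
Then $\rho=(1+o(1))n^{-1/4+2\varepsilon}$ and $\Lambda=\sqrt d\,n^{\varepsilon/2+o(1)}$.

*The map.* Draw independent variables $u_i\sim N(0,1)$, $\zeta_{ij}\sim N(0,1)$ and $\chi_{ij}\sim\operatorname{Bernoulli}(d/n)$, for $i,j\le n$. Set
$$V_{ij}=\chi_{ij}(u_i+\zeta_{ij})-\frac dn\,u_i.$$
Except with negligible probability, all $|u_i|$ and $|\zeta_{ij}|$ are at most $\log n$. Condition on this event and on $u$. The entries of $V$ are then independent, centered and bounded by $3\log n$, with variances at most $2(d/n)\log^2n$. The matrix Bernstein inequality [19] gives
$$\Pr(\|V\|>\Lambda)\le2n\exp\Bigl(-\frac{\Lambda^2}{4d\log^2n+3\Lambda\log n}\Bigr),$$
which is negligible.

Apply Lemma 7 with $U=V/\Lambda$. From now on we use the exact law of $A$ given there, without the conditioning above. With a fresh standard Gaussian vector $g_2$, output
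$$D=L\Bigl[\frac{A}{2\sqrt n},\ I_n\Bigr],\qquad w=\frac{u}{\sqrt5\,\sigma},\qquad\widetilde y=w+\frac2{\sqrt5}\,g_2.$$

*Null case.* Here $D$ is independent of $(w,\widetilde y)$. Given $\widetilde y$, the coordinates of $w$ are independent Gaussians with variance $(5\sigma^2+5/4)^{-1}\to4/5$.

*Planted case.* Put $m_i=\sum_{j\in T}\chi_{ij}$, a binomial variable with mean $\rho$. Except with negligible probability, $\max_im_i\le\log n$ and $\sum_im_i\le2dt$. Condition on $T$, $S$ and a mask $\chi$ with these two properties.

Let $z=A1_S/\sqrt k$. Since $\mu\sqrt k/\Lambda=\beta/\rho$, we have
$$z_i=\frac\beta\rho\bigl[(m_i-\rho)u_i+\sqrt{m_i}\,\zeta_i'\bigr]+\xi_i,$$
where all the $u_i,\zeta_i',\xi_i$ are independent standard normals. The remaining part of $A$, namely $A(I-1_S1_S^T/k)$, is independent of $(u,z)$. So, given $A$, the $u_i$ are independent Gaussians whose laws are determined by the $z_i$. There are two kinds of rows.

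If $m_i=0$, then $z_i=-\beta u_i+\xi_i$. The conditional mean of $u_i$ is $-\beta\sigma^2z_i$, and its conditional variance is $\sigma^2$.

If $m_i\ge1$, put $\gamma=\beta/\rho$. The conditional variance of $u_i$ is
$$\frac{1+\gamma^2m_i}{1+\gamma^2m_i+\gamma^2(m_i-\rho)^2}\ \ge\ \frac1{1+m_i}\ \ge\ \sigma^2.$$
We may therefore split off an independent Gaussian of variance exactly $\sigma^2$ from these coordinates as well.

On an enlarged probability space, this gives
$$u=-\beta\sigma^2z+o+\sigma g_1. \tag{6}$$
Here $o$ vanishes wherever $m_i=0$, and $g_1$ is standard Gaussian and independent of $(A,o,T,S,\chi)$. Dividing (6) by $\sqrt5\,\sigma$ yields
$$w=Dv+\frac{g_1}{\sqrt5},\qquad v=\Bigl(-\frac{2\beta\sigma\sqrt n}{\sqrt5\,L\sqrt k}\,1_S,\ \ \frac{o}{\sqrt5\,\sigma L}\Bigr).$$
Thus $\widetilde y=Dv+g$, where $g=(g_1+2g_2)/\sqrt5$ is standard Gaussian and independent of $(D,v)$. Also $\|w-Dv\|^2=\|g_1\|^2/5$.

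It remains to check the bounds. The vector $v$ has at most $k+2dt\le s$ nonzero entries. Since $\beta\sigma\le1$, its first block is bounded by $n^{-1/8}$. By (6) and Gaussian tail bounds, $\|o\|_\infty\le(\log n)^C/\rho$ except with negligible probability. The second block is then bounded by $n^{-2\varepsilon+o(1)}$. Finally, $\|A_j\|\le\|\Xi_j\|+\mu\|U1_T\|\le2\sqrt n$ for all $j$, except with negligible probability.

These bounds on $D$ and $v$ depend only on $(D,v)$. Conditioning on them changes the law negligibly and preserves the independence of $g_1$ and $g_2$. ∎

### 6.3. Proof of Proposition 12 in case (A)

Put $\varepsilon=\gamma/32$, $\omega=\min(x,h)/2$ and $n=\lceil p^\omega\rceil$. With $s,N,L$ as in Proposition 11, let $B=\lceil p^x/s\rceil$. Then $Bs=p^{x+o(1)}$ and $B(N+n)\le p^{x+h}$.

Given a BPC instance, generate $B-1$ independent planted instances, and insert the given one at a uniformly random position among them. Apply Proposition 11 to each. Let
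$$X=\frac1{a(Bs)}\operatorname{diag}(D^{(1)},\dots,D^{(B)}),$$
padded with zero columns to have $p$ columns, and concatenate the responses. In the planted case this is a regression problem with parameter $a(Bs)(v^{(1)},\dots,v^{(B)},0)\in\Theta$.

We now bound its minimax risk. By (A), for $Bs\le j\le B(N+n)$,
$$a(j)\le p^{o(1)}a(Bs)\,(j/Bs)^{-1-\gamma}.$$
Take $m=Bs\lceil n^{1/8}\rceil$. Restrict any $\theta\in\Theta$ to the $B(N+n)$ coordinates that are in use. By (1), the restriction satisfies
$$\sum_{j>m}\theta_j^*\le p^{o(1)}Bs\,a(Bs)\,n^{-\gamma/8}.$$
The columns of $X$ have norm at most $L/a(Bs)$. Lemma 4(2) gives
$$R^*(X\Theta)\le p^{o(1)}Bs\bigl(n^{1/8}+Ln^{-\gamma/8}\bigr)\le Bn^{1-\gamma/16+o(1)}.$$

Put $c=\omega\gamma/20$. A $p^c$-optimal estimator has total risk $o(Bn)$. In the planted case the blocks are independent and identically distributed, so the position of the given instance is independent of the estimator's input. Its expected error on that block is therefore $o(n)$, which is (3). In the null case the other blocks are independent of the given one, so the test following (3) remains valid. This contradicts BPC. ∎

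### 6.4. Proof of Proposition 12 in case (B)

Choose $\eta>0$ such that both inequalities in (B) hold with slack $\eta$. Fix $0<\varepsilon<\min(\eta,\delta,h-\delta)/8$. Put
$$B=\lceil p^{x-h}\rceil,\quad N=\lfloor p^{x+h}/B\rfloor,\quad k=\lceil p^{h-\varepsilon}\rceil,\quad n=\lceil p^{2h-2\delta}\rceil,\quad t=\lceil p^{h-\delta-\varepsilon}\rceil.$$
Since $N=p^{2h+o(1)}$, these parameters are covered by BPC.

*The regression problem.* Apply Lemma 7 with $U$ equal to a standard Gaussian matrix divided by $3\sqrt n$. In the planted case,
$$A=\nu\,u1_S^T+\Xi,\qquad u\sim N(0,I_n),\qquad\nu^2=\frac{\mu^2t}{9n}.$$
We have
$$E:=\nu^2n=p^{h-\delta-\varepsilon+o(1)},\qquad k\nu^2=p^{\delta-2\varepsilon+o(1)}\to\infty.$$

Given $i\ne j$, let $A'$ be $A$ with these two columns deleted. Put
$$c_0=\frac{\nu^2}{1+(k-2)\nu^2},\qquad\sigma^2=1+c_0,\qquad\tau=\frac{c_0}{\sigma\,a(kB)}.$$
Divide the first $(N-2)B$ coordinates of $\mathbb R^p$ into blocks of size $B$, and let $\overline\theta$ be the vector of block averages. Define the design by $X\theta=\tau A'\overline\theta$, and take the response $\widetilde y=A_i/\sigma$.

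Suppose that the instance is planted and $i,j\in S$. Put $S'=S\setminus\{i,j\}$. Gaussian conditioning shows that, given $A'$ and $S$,
$$A_i\sim N(c_0A'1_{S'},\ \sigma^2I).$$
Thus $\widetilde y=X\theta+g$ exactly, where $\theta$ equals $a(kB)$ on the blocks indexed by $S'$ and vanishes elsewhere. This vector lies in $\Theta$.

We have $(k-2)c_0\to1$, $\sigma\to1$ and $n/k=o(E)$. Hence, with probability $1-o(1)$,
$$\|X\theta-\nu u\|^2=o(E),\qquad\|\nu u\|^2=(1+o(1))E. \tag{7}$$

*The minimax risk.* Let $\theta$ now be any element of $\Theta$. Since $f$ is 1-Lipschitz, (1) gives
$$\overline\theta_l^*\le\frac1{lB}\sum_{r\le lB}a(r)\le p^{o(1)}a(lB).$$
Put $m=\lceil p^{h-\delta-3\varepsilon}\rceil$, and let $\Xi'$ be the noise part of $A'$. Let $\theta^\circ$ be $\overline\theta$ with its $m$ largest entries in absolute value set to zero. Then $X\theta$ is within distance $\tau\|\Xi'\theta^\circ\|$ of a subspace spanned by $u$ and $m$ columns of $\Xi'$.

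Split $\theta^\circ$ according to the ranks $(l,2l]$, for $l=m,2m,4m,\dots$. Each piece has at most $l$ entries, of size at most $\overline\theta_l^*$. By Lemma 6, with probability $1-o(1)$ and simultaneously for all $\theta\in\Theta$,
$$\tau^2\|\Xi'\theta^\circ\|^2\le p^{o(1)}\max_{m\le l\le N}\frac{n+l}{k}\cdot\frac{l\,a(lB)^2}{k\,a(kB)^2}. \tag{8}$$

Write $y=\log_p(lB)$. Up to $o(1)$, it lies in $[x-\delta-3\varepsilon,\,x+h]$. The last fraction in (8) equals $p^{\phi(y)-\phi(x-\varepsilon)+o(1)}$. We bound the two terms of $n+l$ separately, using that $\phi$ is 1-Lipschitz.

For the term $n$, the second inequality in (B) bounds the exponent by
$$(2h-2\delta)-(h-\varepsilon)+(\delta-\eta+4\varepsilon)=h-\delta-\eta+5\varepsilon.$$
For the term $l$, the function $y+\phi(y)$ is nondecreasing, so the largest exponent occurs at $y=x+h$. The first inequality in (B) bounds it by
$$2h-(h-\varepsilon)+(-\delta-\eta+\varepsilon)=h-\delta-\eta+2\varepsilon.$$
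Both exponents are at most $h-\delta-3\varepsilon$. Lemma 4(1), applied to at most $N^m$ subspaces of dimension at most $m+1$, now gives
$$R^*(X\Theta)\le p^{h-\delta-3\varepsilon+o(1)}=p^{-2\varepsilon+o(1)}E$$
with probability $1-o(1)$.

A $p^\varepsilon$-optimal estimator therefore has squared error $o(E)$ with probability $1-o(1)$. By (7), its output is within distance $o(\|\nu u\|)$ of $\nu u$, and it has not used the column $A_j$. By Lemma 8, this contradicts BPC. ∎

## References

[1] Berthet, Q. and Rigollet, P. (2013). Complexity theoretic lower bounds for sparse principal component detection. In *Proc. COLT*.

[2] Brennan, M. and Bresler, G. (2020). Reducibility and statistical-computational gaps from secret leakage. In *Proc. COLT*.

[3] Brennan, M., Bresler, G. and Huleihel, W. (2018). Reducibility and computational lower bounds for problems with planted sparse structure. In *Proc. COLT*.

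[4] Bresler, G., Park, S. M. and Persu, M. (2018). Sparse PCA from sparse linear regression. In *Proc. NeurIPS*.

[5] Buhai, R.-D., Ding, J. and Tiegel, S. (2024). Computational-statistical gaps for improper learning in sparse linear regression. In *Proc. COLT*.

[6] Donoho, D. L. (1994). Statistical estimation and optimal recovery. *Ann. Statist.* **22** 238–270.

[7] Donoho, D. L., Liu, R. C. and MacGibbon, B. (1990). Minimax risk over hyperrectangles, and implications. *Ann. Statist.* **18** 1416–1437.

[8] Foster, D., Karloff, H. and Thaler, J. (2015). Variable selection is hard. In *Proc. COLT*.

[9] Gupte, A., Vafa, N. and Vaikuntanathan, V. (2024). Sparse linear regression and lattice problems. In *Proc. TCC*.

[10] Juditsky, A. and Nemirovski, A. (2018). Near-optimality of linear recovery in Gaussian observation scheme under $\|\cdot\|_2^2$-loss. *Ann. Statist.* **46** 1603–1629.

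[11] Juditsky, A. and Nemirovski, A. (2020). On polyhedral estimation of signals via indirect observations. *Electron. J. Stat.* **14** 458–502.

[12] Kelner, J., Koehler, F., Meka, R. and Rohatgi, D. (2024). Lasso with latents: Efficient estimation, covariate rescaling, and computational-statistical gaps. In *Proc. COLT*.

[13] Ledoux, M. and Talagrand, M. (1991). *Probability in Banach Spaces*. Springer, Berlin.

[14] Ma, Z. and Wu, Y. (2015). Computational barriers in minimax submatrix detection. *Ann. Statist.* **43** 1089–1116.

[15] Neykov, M. (2025). Polynomial-time near-optimal estimation over certain type-2 convex bodies. arXiv:2512.22714.

[16] Neykov, M. (2026). Fast near-optimal estimation over symmetric norm balls. arXiv:2606.01554.

[17] Raskutti, G., Wainwright, M. J. and Yu, B. (2011). Minimax rates of estimation for high-dimensional linear regression over $\ell_q$-balls. *IEEE Trans. Inform. Theory* **57** 6976–6994.

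[18] She, Y. and Owen, A. B. (2011). Outlier detection using nonconvex penalized regression. *J. Amer. Statist. Assoc.* **106** 626–639.

[19] Tropp, J. A. (2012). User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.* **12** 389–434.

[20] Wang, T., Berthet, Q. and Plan, Y. (2016). Average-case hardness of RIP certification. In *Proc. NeurIPS*.

[21] Zhang, L. (2013). Nearly optimal minimax estimator for high-dimensional sparse linear regression. *Ann. Statist.* **41** 2149–2175.

[22] Zhang, Y., Wainwright, M. J. and Jordan, M. I. (2014). Lower bounds on the performance of polynomial-time algorithms for sparse linear regression. In *Proc. COLT*.
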